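\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\ml}{\mathcal}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Density of sparse horocycle orbits]{Density of horocycle orbits at all polynomial and sublacunary times on typical hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sample the horocycle flow of a closed hyperbolic surface of genus $g\geq 2$ at times $P(r_n)$, where $r_n\to+\infty$ is a given sequence with $r_{n+1}/r_n\to1$. We prove that, outside a subset of Teichm\"uller space of Hausdorff dimension at most $2$, the sampled orbit is dense for every initial point and every nonconstant real polynomial $P$. For these surfaces, this settles the density form of the Margulis--Shah conjecture in all degrees. The orbits also equidistribute along a set of scales of positive lower logarithmic density. For lacunary times, density fails on every surface.
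\end{abstract}

\maketitle

\section{Introduction}

Let $G=\mathrm{PSL}_2(\IR)$, and let $\Gamma\subset G$ be the fundamental group of a closed oriented hyperbolic surface of genus $g\geq2$. The unit tangent bundle $X=\Gamma\backslash G$ carries the Haar probability measure $m$ and the right actions of
$$u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_y=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\qquad \bar u_t=\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
The horocycle flow $(u_t)$ is uniquely ergodic~\cite{Fu73}, so all its orbits equidistribute. This article is about the sequences
\begin{equation}\label{e:orbit}
(xu_{t_n})_{n\geq1},\qquad x\in X,
\end{equation}
in which an orbit is observed only at sparse times $t_n$. A conjecture attributed to Margulis and Shah~\cite{Ma00,Sh94} predicts that \eqref{e:orbit} equidistributes for \emph{every} $x$ when $t_n$ runs over the primes or over the values of a polynomial; see~\cite{FKR24} for a recent account. Its weaker form asks that these sequences be dense.

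For almost every $x$, equidistribution follows from Bourgain's ergodic theorems~\cite{Bo89}, and Katz bounded the dimension of the set of exceptional points~\cite{Ka21}. Much less is available for all points. Venkatesh proved equidistribution for $t_n=n^{1+\gamma}$ with $\gamma$ small~\cite{Ve10}, and the range was made independent of the surface in~\cite{TV15,FFT16}, reaching $\gamma<1/13$. Partial results for primes and almost primes appear in~\cite{SU15,Mc19}, and products of two primes are treated for arithmetic lattices in~\cite{FKR24}. On the density problem, the closest work is that of Kanigowski and Radziwi\l\l~\cite{KR25}; see also~\cite{An26}. On noncompact quotients, they show that nonperiodic orbits are dense at the times $n^{2-\delta}$, and at prime times under the Hardy--Littlewood conjecture. All these results on every orbit stop short of quadratic growth.

We shall let the surface vary, and obtain density \emph{with no restriction on the degree}, in every genus. The starting point is an idea that Rivi\`ere used for the perturbed Schr\"odinger equation~\cite{Ri14}, following his work with Eswarathasan~\cite{EsRi14}. A perturbation of size $\eps$ of the geodesic flow acts after a time $T$ like the horocycle flow for a time $\eps e^T\beta$, where $\beta$ is an explicit function. Unique ergodicity can then be applied, and it does not depend on where the unperturbed trajectory is. The link with \eqref{e:orbit} is the identity
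\begin{equation}\label{e:renorm}
xu_t=(xa_N)\,u_{t/N}\,a_{1/N}.
\end{equation}
It shows that a deformation of the hyperbolic structure of size about $1/N$ slides each point $xu_t$, $t\leq N$, along its own horocycle. We prove that very few of these slides can leave the sample biased. This can be used at each scale $N$ in turn, and it only requires that the sample become dense in $[0,1]$ after division by $N$, however slowly.

\begin{rema}
We do not prove the full conjecture. A small set of surfaces is excluded, and we cannot decide whether a given surface belongs to it. Moreover, equidistribution is obtained along a large set of scales, and not along all of them.
\end{rema}

\section{Statement of the main results}

An increasing sequence $(r_n)_{n\geq1}$ of positive numbers is called \emph{sublacunary} if
\begin{equation}\label{e:sublac}
r_n\to+\infty\quad\text{and}\quad r_{n+1}/r_n\to1.
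\end{equation}
Examples are the integers, the primes, the powers $n^c$ with $c>0$, the numbers $2^i3^j$ in increasing order, and $\exp(n/\log n)$ for $n\geq3$. For the circle, one has the following classical result~\cite{Bos94}, which we quote for comparison only.

\begin{theo}[Boshernitzan]
If $(r_n)$ is sublacunary, the set of $\alpha\in\IR$ such that $(\alpha r_n)$ is not dense modulo $1$ has Hausdorff dimension $0$.
\end{theo}

In our statement, the hyperbolic structure takes the place of $\alpha$. There is an additional difficulty. All the orbits of a rotation are translates of one another, whereas here an unfavourable initial point may be chosen for each surface.

\subsection{Empirical measures}

Let $\ml T_g$ be the Teichm\"uller space, identified with $\IR^{6g-6}$ by Fenchel--Nielsen coordinates. For $s\in\ml T_g$, we write $X_s$ for the unit tangent bundle and $m_s$ for its Haar probability measure. Set $r_0=0$, and denote by $[r]$ the largest $r_n$ which is $\leq r$. For $x\in X_s$, a real polynomial $P$ and $R\geq1$, we define
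\begin{equation}\label{e:empirical}
\mu_{x,P,R}(f):=\frac1R\int_0^Rf\left(xu_{P([r])}\right)dr,\qquad f\in\ml C^0(X_s).
\end{equation}
If $r_n=n$ and $R$ is an integer, this is the usual average $\frac1R\sum_{0\leq n<R}f(xu_{P(n)})$. The lower logarithmic density of a Borel set $S\subset[1,+\infty)$ is
$$\underline{\mathrm{dens}}(S):=\liminf_{R\to+\infty}\frac1{\log R}\int_{S\cap[1,R]}\frac{dr}r.$$
We let $\Theta(x,P)\in[0,1]$ be the supremum of $\underline{\mathrm{dens}}(S)$ over all $S$ such that $\mu_{x,P,R}\to m_s$ weakly as $R\to+\infty$ in $S$. Bounded sets $S$ are allowed, and have density $0$. Since $m_s$ has full support, \emph{the sequence $(xu_{P(r_n)})_{n\geq1}$ is dense as soon as $\Theta(x,P)>0$}.

\subsection{Main theorem}

\begin{theo}\label{t:main}
Let $g\geq2$, and let $(r_n)$ be sublacunary.
\begin{enumerate}
\item There is a set $\ml E\subset\ml T_g$ of Hausdorff dimension at most $2$ such that $\Theta(x,P)>0$ for every $s\notin\ml E$, every $x\in X_s$ and every nonconstant real polynomial $P$.
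\item Let $P$ be a nonconstant real polynomial and let $0<\theta<1$. Then
$$\dim_H\left\{s\in\ml T_g:\ \Theta(x,P)<\theta\text{ for some }x\in X_s\right\}\leq2+\theta(6g-5).$$
In particular, for almost every $s$ and every $x\in X_s$, one has $\Theta(x,P)\geq1-\frac3{6g-5}$.
\item Let $s\in\ml T_g$ be arbitrary and let $d\geq6$. For Lebesgue almost every real polynomial $P$ of degree $d$ and every $x\in X_s$, one has $\Theta(x,P)\geq1-\frac6{d+1}$.
\end{enumerate}
\end{theo}

The three parts follow from proposition~\ref{p:count} below. In (1), the same set $\ml E$ serves for uncountably many polynomials. In (2), the bounds depend neither on the degree nor on the sequence. Part (3) applies to all surfaces, including the arithmetic ones.

\subsection{Some corollaries}

Applying (1) to three sequences, we obtain the following statement.

\begin{coro}\label{c:dense}
For all $s\in\ml T_g$ outside a set of Hausdorff dimension at most $2$, for every $x\in X_s$ and for every nonconstant real polynomial $P$, each of the sets
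$$\{xu_{P(n)}:n\geq1\},\qquad\{xu_{P(p)}:p\text{ prime}\},\qquad\{xu_{P(2^i3^j)}:i,j\geq0\}$$
is dense in $X_s$.
\end{coro}

\begin{rema}
Condition \eqref{e:sublac} cannot be relaxed to $\limsup r_{n+1}/r_n\leq q$ for any $q>1$. Indeed, appendix~\ref{a:lacunary} shows that every surface has an orbit which is not dense at the times $q^n$.
\end{rema}

Part (2) constrains all the limits of the logarithmic averages.

\begin{coro}\label{c:log}
For almost every $s\in\ml T_g$, for every $x\in X_s$ and for every nonconstant polynomial $P$ with integer coefficients, any weak accumulation point $\mu$ of
$$\frac1{\log M}\sum_{n=1}^M\frac1n\,\delta_{xu_{P(n)}},\qquad M\to+\infty,$$
satisfies $\mu\geq\left(1-\frac3{6g-5}\right)m_s$.
\end{coro}

Indeed, for $r_n=n$ and $f\geq0$ continuous, Fubini's theorem gives
$$\sum_{n=1}^M\frac1nf(xu_{P(n)})=\int_1^M\mu_{x,P,R}(f)\frac{dR}R+\ml O(1).$$
Hence $\mu(f)\geq\Theta(x,P)\,m_s(f)$, and there are only countably many $P$ to consider.

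\subsection{Organization of the article}

Section~\ref{s:background} describes the geodesic and horocycle flows over Teichm\"uller space. Section~\ref{s:reduction} reduces theorem~\ref{t:main} to a counting estimate at a single scale. Section~\ref{s:perturbation} proves this estimate by converting deformations into horocyclic motions. It relies on a smoothing theorem for families of continuous functions, which is proved in section~\ref{s:smoothing}. Appendix~\ref{a:lacunary} deals with lacunary times.

\section{Properties of the flows over Teichm\"uller space}\label{s:background}

Let $\Pi$ be the fundamental group of the closed surface of genus $g$. We use two standard facts on Teichm\"uller space~\cite{We60,Wo82}.
\begin{itemize}
\item[(F1)] There are holonomy representations $\rho_s:\Pi\to G$ depending smoothly on $s\in\ml T_g$. The quotient $\ml X$ of $\ml T_g\times G$ by the action $\alpha\cdot(s,h)=(s,\rho_s(\alpha)h)$ is a smooth manifold, and the projection $\pr:\ml X\to\ml T_g$ is a proper submersion with fibres $X_s$.
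\item[(F2)] If the lengths of all closed geodesics have zero derivative along a tangent vector to $\ml T_g$, then this vector is zero.
\end{itemize}
The group $G$ acts on $\ml X$ on the right. It preserves each fibre, and the smooth volume given by the product of the Lebesgue and Haar measures. We write $\bv\cdot\gamma$ for the induced action on tangent vectors. A vector is called \emph{vertical} if it is tangent to a fibre. For $K\subset\ml T_g$ compact, the set $\ml X_K:=\pr^{-1}(K)$ is compact and $G$-invariant.

Let $\bU,\mathbf A,\bar\bU$ be the generators of $u_t$, $a_{e^t}$ and $\bar u_t$. Choose smooth vector fields $H_1,\dots,H_{6g-6}$ on $\ml X$ which lift the coordinate fields of $\ml T_g$. We declare the resulting frame to be orthonormal. This defines a complete Riemannian metric for which $\pr$ is $1$-Lipschitz.

\begin{lemm}\label{l:beta}
There is a continuous $1$-form $\beta$ on $\ml X$ with the following properties. For $K$ compact and $\bv$ based in $\ml X_K$,
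\begin{align}
\|\bv\cdot a_y\|&\leq C_K\max(y,y^{-1})\|\bv\|&&(y>0),\label{e:lipschitz}\\
\bv\cdot a_{1/N}&=N\beta(\bv)\bU+\ml O_K\big((1+\log N)\|\bv\|\big)&&(N\geq1).\label{e:beta}
\end{align}
Moreover $\beta(\bU)=1$, $\beta(\mathbf A)=\beta(\bar\bU)=0$, and
\begin{equation}\label{e:beta-inv}
\beta(\bv\cdot a_y)=y^{-1}\beta(\bv),\qquad\beta(\bv\cdot\bar u_t)=\beta(\bv).
\end{equation}
\end{lemm}

\begin{proof}
Let $\bv$ be based at $z$, and let $(p,q,\bar p,\nu)(t)\in\IR^3\times\IR^{6g-6}$ be the coordinates of $\bv\cdot a_{e^{-t}}$ in our frame. The brackets $[\mathbf A,H_i]$ are vertical. Hence, for some smooth map $\varphi:\ml X\to\IR^{6g-6}$,
$$\dot\nu=0,\qquad\dot p=p+\langle\varphi(za_{e^{-t}}),\nu\rangle,\qquad\dot q=\ml O_K(|\nu|),\qquad\dot{\bar p}=-\bar p+\ml O_K(|\nu|).$$
Integrating these equations gives \eqref{e:lipschitz} and \eqref{e:beta}, with
\begin{equation}\label{e:beta-def}
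\beta(\bv):=p(0)+\int_0^{+\infty}e^{-t}\langle\varphi(za_{e^{-t}}),\nu\rangle\,dt.
\end{equation}
In particular, $\beta(\bv)$ is the limit of the first coordinate of the bounded vectors $N^{-1}\bv\cdot a_{1/N}$. This gives \eqref{e:beta-inv}, since $\bar u_ta_{1/N}=a_{1/N}\bar u_{t/N}$ and $\bar u_{t/N}\to\mathrm{Id}$.
\end{proof}

Formula \eqref{e:beta-def} is the counterpart, for a deformation of the hyperbolic structure, of the function $\beta^u_V$ of~\cite{EsRi14,Ri14}. We also need unique ergodicity to be uniform with respect to the surface.

\begin{lemm}\label{l:ue}
Let $K$ be compact, and let $f\in\ml C^0(\ml X_K)$ satisfy $m_s(f)=0$ for all $s\in K$. Then $\frac1T\int_0^Tf(yu_t)dt\to0$ as $T\to+\infty$, uniformly for $y\in\ml X_K$.
\end{lemm}

\begin{proof}
Otherwise, a sequence of orbit segments of diverging lengths has a weak limit $\mu$ with $\mu(f)\neq0$. After extraction, their projections converge to some $s\in K$. Then $\mu$ is a $u_t$-invariant probability measure on $X_s$. By Furstenberg's theorem~\cite{Fu73}, $\mu=m_s$, a contradiction.
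\end{proof}

\section{Reduction to a single scale}\label{s:reduction}

Fix $d\geq1$, and set
$$P_b(t):=t^d+\sum_{i=1}^{d-1}b_it^i,\qquad b\in\IR^{d-1}.$$
In this section and the next, $K\subset\ml T_g$ is either a closed ball or a point, and we set $D_K=6g-6$ or $D_K=0$ accordingly. Likewise, $B\subset\IR^{d-1}$ is either a closed cube or a point, and we set $D_B=\sum_{i=1}^{d-1}i/d=(d-1)/2$ or $D_B=0$ accordingly. Supremum norms of functions on $\ml X$ are taken over $\ml X_K$.

\subsection{Statement of the main estimate}

\begin{prop}\label{p:count}
Let $0<\theta<1$, and set $\Delta:=2+\theta(D_K+D_B+1)$. The image of
$$\{(x,b)\in\ml X_K\times B:\ \Theta(x,P_b)<\theta\}$$
in $K$ has Hausdorff dimension at most $\Delta$. If $\Delta<D_B$, its image in $B$ has Lebesgue measure zero.
\end{prop}

\begin{proof}[Proof of theorem~\ref{t:main}]
A polynomial with positive leading coefficient can be written $P=\lambda P_b+c$. Then
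$$xu_{P(r)}=(xu_ca_\lambda)\,u_{P_b(r)}\,a_\lambda^{-1},$$
so that $\Theta(x,P)=\Theta(xu_ca_\lambda,P_b)$. If the leading coefficient is negative, we apply the automorphism $\iota$ of $G$ given by conjugation by $\mathrm{diag}(1,-1)$. It sends $u_t$ to $u_{-t}$. The family $\iota\circ\rho_s$ still satisfies (F1) and (F2), which are the only properties of $\rho_s$ that we use. It is therefore enough to treat the polynomials $P_b$.

For (1), take a ball $K$ and a cube $B$, let $\theta\to0$, and take a countable union over $K$, $B$ and $d$. For (2), take $B$ to be a point. Then $\Delta=2+\theta(6g-5)$, which is smaller than $6g-6$ when $\theta<1-3/(6g-5)$. For (3), take $K=\{s\}$ and a cube $B$. Then $\Delta<D_B$ when $\theta<(d-5)/(d+1)$.
\end{proof}

\subsection{Preliminary observations}

Let $\ml F=-\ml F$ be a finite set of smooth functions on $\ml X$ with zero mean on each fibre, and let $\delta>0$. We set
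$$S_{\ml F,\delta}(x,b):=\{R\geq1:\ \mu_{x,P_b,R}(f)\leq2\delta\text{ for all }f\in\ml F\},$$
$$\Omega_{\ml F,\delta}:=\{(x,b)\in\ml X_K\times B:\ \underline{\mathrm{dens}}(S_{\ml F,\delta}(x,b))<\theta\}.$$
It suffices to prove the conclusions of proposition~\ref{p:count} for each $\Omega_{\ml F,\delta}$.

To see this, choose an increasing sequence $(\ml F_q)$ whose union is dense among the continuous functions on $\ml X_K$ with zero mean on each fibre. Suppose that $(x,b)$ lies in none of the $\Omega_{\ml F_q,1/q}$. The sets $S_q=S_{\ml F_q,1/q}(x,b)$ decrease. There is an increasing sequence $R_q\to+\infty$ such that $\int_{S_q\cap[1,R]}dr/r\geq(\theta-1/q)\log R$ for $R\geq R_q$. The set $S=\bigcup_qS_q\cap[1,R_{q+1})$ has lower logarithmic density at least $\theta$, and $S\cap[R_q,+\infty)\subset S_q$. Thus $\Theta(x,P_b)\geq\theta$.

From now on, $\ml F$ and $\delta$ are fixed. We say that $(x,b)$ is \emph{$N$-biased} if
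$$\mu_{x,P_b,N^{1/d}}(f)>\delta\quad\text{for some }f\in\ml F.$$
In view of \eqref{e:renorm}, the natural distance at time $N$ is
$$\dist_N\big((x,b),(x',b')\big):=\max\Big\{N\dist(xa_N,x'a_N),\ \max_{1\leq i<d}N^{i/d}|b_i-b'_i|\Big\}.$$
The following estimate is proved in section~\ref{s:perturbation}.

\begin{prop}\label{p:step}
Let $\eps>0$. For every sufficiently large $W$, there is $N_0$ such that the following holds for $N\geq N_0$. Let $E\subset\ml X_K\times B$ have diameter at most $2$ for $\dist_{N/W}$, and be $1$-separated for $\dist_N$. Then
\begin{enumerate}
\item $\sharp E\leq W^{D_K+D_B+3+\eps}$;
\item $\sharp E\leq W^{2+\eps}$ if all the points of $E$ are $N$-biased.
\end{enumerate}
\end{prop}

The exponent in (2) does not depend on the number of parameters. This is why the degree plays no role in theorem~\ref{t:main}(1).

\subsection{Proof of proposition~\ref{p:count}}

\subsubsection{Discretizing the scales}
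Choose $\tau>0$ with $2\tau\|f\|_\infty\leq\delta$ for all $f\in\ml F$. If $R\leq R'\leq e^\tau R$, the averages \eqref{e:empirical} of $f$ at $R$ and at $R'$ differ by at most $\delta$. Hence, if $(x,b)$ is not $e^{j\tau}$-biased,
$$[e^{j\tau/d},e^{(j+1)\tau/d}]\subset S_{\ml F,\delta}(x,b).$$
Fix $\eps>0$. Take $W=e^{\ell\tau}$, where the integer $\ell$ is so large that proposition~\ref{p:step} applies and $W^\eps\geq2$. Let $\Omega_n$ be the set of $(x,b)$ which are $e^{j\tau}$-biased for all but at most $\theta\ell n$ of the integers $1\leq j\leq\ell n$. By the inclusion above, every point of $\Omega_{\ml F,\delta}$ belongs to infinitely many $\Omega_n$.

\subsubsection{Covering $\Omega_n$}
Let $(x,b)\in\Omega_n$. By pigeonholing modulo $\ell$, there are $j_0\in\{1,\dots,\ell\}$ and $\ml J\subset\{0,\dots,n-1\}$, with $\sharp\ml J\leq\theta n$, such that $(x,b)$ is biased at the scale $M_i:=e^{j_0\tau}W^i$ for every $i\in\{0,\dots,n-1\}\setminus\ml J$. There are at most $\ell2^n$ pairs $(j_0,\ml J)$. We fix one, and let $\Omega'$ be the corresponding subset of $\Omega_n$.

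Let $i_0$ be the first index with $M_{i_0}\geq N_0$. By compactness, $\Omega'$ can be split into pieces of $\dist_{M_{i_0}}$-diameter at most $2$, whose number is bounded independently of $n$ and $\ml J$. Suppose that $\Omega'$ has been split into pieces of $\dist_{M_{i-1}}$-diameter at most $2$. In each piece, take a maximal $1$-separated set for $\dist_{M_i}$, and split the piece using the unit balls around its points. By proposition~\ref{p:step}, this multiplies the number of pieces by at most $W^{2+\eps}$ if $i\notin\ml J$, and by at most $W^{D_K+D_B+3+\eps}$ if $i\in\ml J$.

We continue up to $i=n-1$ and sum over $(j_0,\ml J)$. For $n$ large, $\Omega_n$ is thus covered by $CW^{n(\Delta+2\eps)}$ sets, each of $\dist_N$-diameter at most $2$ for some $N\geq W^{n-1}$. Here $C$ does not depend on $n$.

\subsubsection{Projecting}
Since $\pr(xa_N)=\pr(x)$, each of these sets has an image in $K$ of diameter at most $2W^{1-n}$. Therefore the image of $\limsup_n\Omega_n$ in $K$ has dimension at most $\Delta+2\eps$. When $B$ is a cube, the image of each set in $B$ lies in a box of volume $\ml O(W^{-nD_B})$. If $\Delta+2\eps<D_B$, the Borel--Cantelli lemma shows that the image of $\limsup_n\Omega_n$ in $B$ is null. As $\Omega_{\ml F,\delta}$ does not depend on $\eps$, the proposition follows.\qed

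\section{Perturbations of the hyperbolic structure}\label{s:perturbation}

We now prove proposition~\ref{p:step}. The argument has three stages:
\begin{enumerate}
\item in paragraph~\ref{ss:slide}, a perturbation of size $1/N$ is replaced by a motion along horocycles;
\item in paragraph~\ref{ss:regular}, we show that the functions describing this motion oscillate at all scales;
\item in paragraph~\ref{ss:ue}, we combine unique ergodicity with the smoothing theorem stated below.
\end{enumerate}

Let $I_0$ be a compact interval. Its \emph{dyadic subintervals} are the closed intervals obtained from it by repeated halving. For $w\in\ml C^0(I_0)$ and $I\subset I_0$, we set
$$|w|_I:=\max_Iw-\min_Iw.$$
Let $A\geq2$ and $0<\lambda<1$. A vector space $V\subset\ml C^0(I_0)$ is called \emph{$(A,\lambda)$-regular} if $\dim V\leq A$ and
\begin{equation}\label{e:regular}
A^{-k}|w|_I\leq|w|_J\leq A\lambda^k|w|_I
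\end{equation}
for all $w\in V$ and all dyadic $J\subset I$ with $|J|=2^{-k}|I|$. Let $\varrho(z):=1/(\pi\cosh z)$, which is a probability density. For a finite nonempty set $E\subset V$ and $\xi\in I_0$, we set
\begin{equation}\label{e:density}
p_\xi(y):=\frac1{\sharp E}\sum_{w\in E}\varrho(y-w(\xi)).
\end{equation}

\begin{theo}\label{t:smoothing}
Given $A$, $\lambda$ and $\eps,\delta_0>0$, there is $L_0$ with the following property. Let $L\geq L_0$, let $V$ be $(A,\lambda)$-regular, and let $E\subset\{w\in V:\|w\|_\infty\leq L\}$ be $1$-separated for the supremum norm. If
$$\frac1{|I_0|}\int_{I_0}\|p'_\xi\|_{L^1(\IR)}\,d\xi\geq\delta_0,$$
then $\sharp E\leq L^{1+\eps}$.
\end{theo}

\subsection{Replacing the perturbation by the horocycle flow}\label{ss:slide}

For a tangent vector $\bv$ to $\ml X$, we set
$$\beta_\bv(\xi):=\beta(\bv\cdot u_\xi),\qquad\xi\in\IR.$$
This is linear in $\bv$ and jointly continuous in $(\bv,\xi)$. The next lemma is our version of the approximation used in~\cite{Ri14}.

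\begin{lemm}\label{l:slide}
Fix $L>0$. As $N\to+\infty$,
$$\dist\left(\exp_z(\bv/N)\,u_\xi a_{1/N},\ zu_\xi a_{1/N}\,u_{\beta_\bv(\xi)}\right)\longrightarrow0,$$
uniformly for $z\in\ml X_K$, $\bv\in T_z\ml X$ with $\|\bv\|\leq L$, and $|\xi|\leq2$.
\end{lemm}

\begin{proof}
Let $\bv_t/N$ be the velocity of the geodesic $t\mapsto\exp_z(t\bv/N)$, $0\leq t\leq1$. This geodesic stays over a fixed compact neighbourhood of $K$, and $\bv_t\to\bv$ uniformly in $T\ml X$. By \eqref{e:beta}, the curve $c(t)=\exp_z(t\bv/N)u_\xi a_{1/N}$ has velocity
$$N^{-1}\bv_t\cdot u_\xi a_{1/N}=\beta_{\bv_t}(\xi)\bU+\ml O(N^{-1}\log N)=\beta_\bv(\xi)\bU+o(1).$$
As $\beta_\bv(\xi)$ is bounded, the curve $t\mapsto c(t)u_{(1-t)\beta_\bv(\xi)}$ has velocity $o(1)$. It joins the two points of the statement.
\end{proof}

\subsection{Oscillations of the sliding functions}\label{ss:regular}

For $\bv=\bU,\mathbf A,\bar\bU$, the number $\beta_\bv(\xi)$ is the upper right entry of $\mathrm{Ad}(u_{-\xi})\bv$. It equals $1$, $\xi$ and $-\xi^2$ respectively. Thus $\bv\mapsto\beta_\bv$ maps the vertical vectors at a point bijectively onto the polynomials of degree at most $2$.

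Let $\gamma\in G$ act on $\IR\cup\{\infty\}$ by homographies, and suppose that $\gamma(\xi)\neq\infty$. The element $u_{-\gamma(\xi)}\gamma u_\xi$ fixes $0$, so it has the form $a_{\gamma'(\xi)}\bar u_t$. Then \eqref{e:beta-inv} gives
\begin{equation}\label{e:equivariance}
\beta_{\bv\cdot\gamma}(\xi)=\frac{\beta_\bv(\gamma(\xi))}{\gamma'(\xi)}.
\end{equation}
Hence $\beta_\bv$ transforms as a vector field on the circle at infinity. Such fields are classical in deformation theory~\cite{Ah61}, and the next lemma is an infinitesimal form of the well known rigidity of smooth boundary conjugacies.

\begin{lemm}\label{l:rough}
If $\beta_\bv$ is of class $\ml C^3$ on a nonempty open interval, then $\bv$ is vertical.
\end{lemm}

\begin{proof}
Let $z$ be the base point of $\bv$. Its stabilizer $\Gamma_z\subset G$ is a cocompact lattice. For $\gamma\in\Gamma_z$, the vector $\bv\cdot\gamma-\bv$ is vertical. By \eqref{e:equivariance},
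$$\frac{\beta_\bv\circ\gamma}{\gamma'}-\beta_\bv\quad\text{is a polynomial of degree at most }2.$$
Every orbit of $\Gamma_z$ on the circle is dense, so $\beta_\bv$ is $\ml C^3$ on $\IR$. Differentiating three times, and using that $\gamma$ is a homography, we find
$$\beta'''_\bv(\gamma(\xi))\,\gamma'(\xi)^2=\beta'''_\bv(\xi).$$
Thus $\beta'''_\bv$ vanishes at the fixed points of the hyperbolic elements of $\Gamma_z$, which are dense. It follows that $\beta_\bv$ is a polynomial of degree at most $2$. After subtracting a vertical vector, we may assume that $\beta_\bv=0$. For $\gamma\in\Gamma_z$, the vertical vector $\bv\cdot\gamma-\bv$ then corresponds to the zero polynomial, so $\bv\cdot\gamma=\bv$.

Write $\bv$ as the velocity at $t=0$ of a curve $z_t$ represented by $(s_t,h_t)\in\ml T_g\times G$. For $\alpha\in\Pi$, the element $\gamma_t=h_t^{-1}\rho_{s_t}(\alpha)h_t$ satisfies $z_t\gamma_t=z_t$. Differentiating this identity and using $\bv\cdot\gamma_0=\bv$, we get $\dot\gamma_0=0$. So the translation length of $\rho_{s_t}(\alpha)$ has zero derivative for every $\alpha$. By (F2), $\dot s_0=0$.
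\end{proof}

Fix $0<\eta<1$ and set $I_0=[\eta,1]$. For $z\in\ml X_K$, $\bv\in T_z\ml X$ and $c\in\IR^{d-1}$, define
$$w_{\bv,c}(\xi):=\beta_\bv(\xi)+\sum_{i=1}^{d-1}c_i\xi^{i/d},\qquad\xi\in I_0.$$
Let $V_z$ be the vector space of these functions.

\begin{lemm}\label{l:regular}
There are $C_1$, $A$ and $\lambda$ such that, for all $z\in\ml X_K$, the space $V_z$ is $(A,\lambda)$-regular and
\begin{equation}\label{e:norms}
C_1^{-1}(\|\bv\|+|c|)\leq\|w_{\bv,c}\|_\infty\leq C_1(\|\bv\|+|c|).
\end{equation}
\end{lemm}

\begin{proof}
If $w_{\bv,c}=0$, then $\bv$ is vertical by lemma~\ref{l:rough}. As distinct powers of $\xi$ are linearly independent, $\bv=0$ and $c=0$. This gives \eqref{e:norms} by compactness.

For $0<\tau\leq1/\eta$, set
$$\phi_\tau(\zeta):=\frac{(1+\tau\zeta)^{1/d}-1}{(1+\tau)^{1/d}-1},\qquad\phi_0(\zeta):=\zeta.$$
This is a continuous family of smooth diffeomorphisms of $[0,1]$. Let $\ml W\subset\ml C^0([0,1])$ be the set of functions $\beta_\bv+Q\circ\phi_\tau$ such that:
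\begin{itemize}
\item $\bv$ is based in $\ml X_K$, and $\beta_\bv$ vanishes at $0$, $1/2$ and $1$;
\item $Q$ is a polynomial of degree at most $2d$ with $Q(0)=0$;
\item $0\leq\tau\leq1/\eta$ and $\|\bv\|+\max_{[0,1]}|Q|=1$.
\end{itemize}
The set $\ml W$ is compact. None of its elements is constant on an interval of positive length. Otherwise $\bv$ would be vertical by lemma~\ref{l:rough}, hence zero because $\beta_\bv$ has three zeros. Then $Q$ would be constant, hence zero as well.

Let $w=w_{\bv,c}\in V_z$ and $I=[\xi_0,\xi_0+y]\subset I_0$. By \eqref{e:equivariance}, one has $\beta_\bv(\xi_0+y\zeta)=\beta_{\bv'}(\zeta)$, where $\bv'=y\,(\bv\cdot u_{\xi_0}a_y)$ is again based in $\ml X_K$. Subtract from $\bv'$ the vertical vector whose polynomial agrees with $\beta_{\bv'}$ at $0$, $1/2$ and $1$, and call the result $\bv''$. Then $w(\xi_0+y\zeta)-\beta_{\bv''}(\zeta)$ is a polynomial of degree at most $2d$ in $(\xi_0+y\zeta)^{1/d}$, and so in $\phi_{y/\xi_0}(\zeta)$. Up to an additive constant, $\zeta\mapsto w(\xi_0+y\zeta)$ is therefore a multiple of an element of $\ml W$.

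By compactness, the elements of $\ml W$ are uniformly bounded and equicontinuous, and their oscillations on each half of $[0,1]$ are bounded below. Hence there are $A$ and $k_0$ such that $|w|_J\geq A^{-1}|w|_I$ when $J$ is a half of $I$, and $|w|_J\leq\frac12|w|_I$ when $J\subset I$ and $|J|\leq2^{-k_0}|I|$. Iterating, and enlarging $A$ so that $A\geq\max(2,\dim V_z)$, we obtain \eqref{e:regular} with $\lambda=2^{-1/k_0}$.
\end{proof}

\subsection{Using unique ergodicity: proof of proposition~\ref{p:step}}\label{ss:ue}

Constants $C$ in this paragraph do not depend on $W$, $N$ or $E$. The symbol $o(1)$ refers to $N\to+\infty$ with $W$ fixed, and is uniform in $E$.

\subsubsection{The volume bound}
Suppose first that $K$ is a ball and $B$ is a cube. To $(x,b)\in E$, attach the product of the open ball of radius $1/(2N)$ around $xa_N$ and of the open box with sides $N^{-i/d}$ centred at $b$. These sets are disjoint, and each has volume at least $C^{-1}N^{-(D_K+3+D_B)}$. Apply $a_{1/W}$ to the first factor. This preserves the volume. By \eqref{e:lipschitz} and the assumption on the diameter of $E$, all the images lie in the product of a ball of radius $CW/N$ and of a box with sides $C(W/N)^{i/d}$. Hence $\sharp E\leq CW^{D_K+3+D_B}$, which proves (1) for $W$ large. If $K$ is a point, the same argument applies inside the fibre. If $B$ is a point, we omit the second factor.

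\subsubsection{Comparing the orbits}
We turn to (2). Choose $\eta$ such that $\eta^{1/d}\|f\|_\infty\leq\delta/4$ for all $f\in\ml F$. Fix $(x_0,b^0)\in E$, and set $z=x_0a_N$. By \eqref{e:lipschitz}, for $N$ large, each $(x,b)\in E$ can be written as
$$xa_N=\exp_z(\bv/N),\qquad b_i=b_i^0+N^{-i/d}c_i,\qquad\|\bv\|\leq CW^2,\qquad|c_i|\leq2W.$$
Since $E$ is $1$-separated for $\dist_N$, the pairs $(\bv,c)$ are $1/2$-separated for $N$ large. By \eqref{e:norms}, the functions $w_{\bv,c}$ are $1/(2C_1)$-separated and bounded by $CW^2$.

For $\xi\in I_0$, set
$$r(\xi):=[(N\xi)^{1/d}],\qquad\xi_N:=\frac{P_{b^0}(r(\xi))}N,\qquad y(\xi):=zu_{\xi_N}a_{1/N}\in\ml X_K.$$
By \eqref{e:sublac}, one has $r(\xi)^d/N=\xi+o(1)$ and $\xi_N=\xi+o(1)$, uniformly on $I_0$. This is the only use of sublacunarity. From \eqref{e:renorm},
$$xu_{P_b(r(\xi))}=\exp_z(\bv/N)\,u_{\xi_N}a_{1/N}\,u_{t(\xi)},\qquad t(\xi)=\sum_ic_i\left(\frac{r(\xi)^d}N\right)^{i/d}.$$
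Lemma~\ref{l:slide} and the continuity of $\beta$ then give, uniformly on $I_0$,
\begin{equation}\label{e:compare}
\dist\left(xu_{P_b(r(\xi))},\ y(\xi)\,u_{w_{\bv,c}(\xi)}\right)=o(1).
\end{equation}
We know nothing about the points $y(\xi)$, but they are the same for all the elements of $E$.

There is $f\in\ml F$ such that $\mu_{x,P_b,N^{1/d}}(f)>\delta$ for at least $\sharp E/\sharp\ml F$ elements of $E$. Let $E_1\subset V_z$ be the set of the corresponding functions $w_{\bv,c}$. Substitute $r=(N\xi)^{1/d}$ in \eqref{e:empirical}, and set $\omega(\xi)=\frac1d\xi^{1/d-1}$. By \eqref{e:compare} and the choice of $\eta$, for $N$ large,
\begin{equation}\label{e:bias}
\int_{I_0}f\left(y(\xi)u_{w(\xi)}\right)\omega(\xi)\,d\xi\geq\frac\delta2\qquad\text{for all }w\in E_1.
\end{equation}
Note that $\int_{I_0}\omega\leq1$, and that $\omega\leq1/\eta$ on $I_0$.

\subsubsection{Unique ergodicity}
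Choose $0<h\leq1/(2C_1)$ such that $h\|\bU f\|_\infty\int|t|\varrho(t)dt\leq\delta/8$ for all $f\in\ml F$. The set $h^{-1}E_1$ is $1$-separated and bounded by $L=CW^2$. Let $p_\xi$ be its density \eqref{e:density}. Averaging \eqref{e:bias} over $E_1$, we get
\begin{equation}\label{e:bias2}
\int_{I_0}\left(\int_\IR f(y(\xi)u_{ht})\,p_\xi(t)\,dt\right)\omega(\xi)\,d\xi\geq\frac{3\delta}8.
\end{equation}
By lemma~\ref{l:ue}, there is $T$, independent of $W$ and $N$, such that $|\frac1T\int_0^Tf(yu_{ht'})dt'|\leq\delta/8$ for all $y\in\ml X_K$. For $0\leq t'\leq T$, one has $\|p_\xi(\cdot-t')-p_\xi\|_{L^1}\leq T\|p'_\xi\|_{L^1}$. Averaging over $t'$, we find that, for every $y\in\ml X_K$,
$$\int_\IR f(yu_{ht})\,p_\xi(t)\,dt\leq\frac\delta8+T\|f\|_\infty\|p'_\xi\|_{L^1}.$$
Together with \eqref{e:bias2}, this yields
$$\int_{I_0}\|p'_\xi\|_{L^1}\,d\xi\geq\frac{\delta\eta}{4T\|f\|_\infty}.$$
The right-hand side does not depend on $W$. For $W$ large, lemma~\ref{l:regular} and theorem~\ref{t:smoothing} give
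$$\sharp E\leq\sharp\ml F\cdot(CW^2)^{1+\eps/4}\leq W^{2+\eps}.$$
This proves proposition~\ref{p:step}.\qed

\section{Smoothing for regular families of functions}\label{s:smoothing}

It remains to prove theorem~\ref{t:smoothing}. It is a projection theorem for the evaluation maps $w\mapsto w(\xi)$. Sharp projection estimates are known for nondegenerate families of smooth functions~\cite{GGW22,Za23}, but lemma~\ref{l:rough} shows that our functions are not smooth. We use a martingale argument instead. It borrows the principle of the drift method of Benoist and Quint~\cite{BQ11}, and the decomposition of entropy over scales of Hochman and Shmerkin~\cite{HS12}.

We may take $I_0=[0,1]$. It is enough to consider a sequence of data $(V,E,L)$ with $L\to+\infty$ and $\sharp E>L^{1+\eps}$, and to prove that
\begin{equation}\label{e:goal}
\int_0^1\|p'_\xi\|_{L^1}\,d\xi\longrightarrow0.
\end{equation}
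Limits below are taken along this sequence. Constants $C$ depend only on $A$ and $\lambda$. We fix an integer $k\geq1$, and let $n$ be the smallest multiple of $k$ such that $4AL\lambda^n<1$. Then $n\to+\infty$, and $n\leq C\log L$ for $L$ large.

\subsection{Preliminary constructions}

\subsubsection{Partitions}
Choose a maximal subset $E_{I_0}\subset E$ which is $1$-separated for $|\cdot|_{I_0}$. Send each element of $E$ to an element of $E_{I_0}$ at distance less than $1$ for this seminorm. If $J$ is a half of the dyadic interval $I$, choose in the same way a maximal subset $E_J\subset E_I$ which is $1$-separated for $|\cdot|_J$, and a map $E_I\to E_J$. The fibres of the composite map $E\to E_J$ form a partition $\ml Q_J$ of $E$, whose elements we call cells.

By \eqref{e:regular}, each element of $E$ is at $|\cdot|_J$-distance at most $\sum_{i\geq0}A\lambda^i$ from its image in $E_J$. With $D:=2A/(1-\lambda)$, we obtain the following properties.
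\begin{itemize}
\item[(P1)] If $J\subset I$, then $\ml Q_I$ refines $\ml Q_J$. If $|J|=2^{-n}$, then $\ml Q_J=\{E\}$.
\item[(P2)] Each cell of $\ml Q_J$ has $|\cdot|_J$-diameter at most $D$.
\item[(P3)] A set of $|\cdot|_J$-diameter at most $R$ meets at most $(2R+2D+1)^A$ cells of $\ml Q_J$.
\end{itemize}
The last one is the volume bound for a separated set in a normed space of dimension at most $A$.

\subsubsection{A martingale}
Let $\xi$, $\bw$ and $Z$ be independent random variables, where $\xi$ is uniform on $[0,1]$, $\bw$ is uniform on $E$, and $Z$ has density $\varrho$. Set $Y:=\bw(\xi)+Z$. Let $I_j$ be the dyadic interval of length $2^{-j}$ containing $\xi$, and let $Q_j$ be the cell of $\ml Q_{I_j}$ containing $\bw$. Let $\ml G_j$ be the $\sigma$-algebra generated by $(\xi,Y,Q_j)$. By (P1), $\ml G_0\supset\ml G_1\supset\dots\supset\ml G_n$. For nonempty $Q\subset E$, we set
$$p_{\xi,Q}(y):=\frac1{\sharp E}\sum_{w\in Q}\varrho(y-w(\xi)),\qquad\sigma_{\xi,Q}:=\frac{p'_{\xi,Q}}{p_{\xi,Q}}.$$
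By Bayes' formula,
$$S_j:=\sigma_{\xi,Q_j}(Y)=\IE\left[\left.\frac{\varrho'(Z)}{\varrho(Z)}\,\right|\ml G_j\right].$$
As $|\varrho'|\leq\varrho$, this is a reversed martingale bounded by $1$. Since $Q_n=E$, the integral in \eqref{e:goal} equals $\IE|S_n|$.

We also have $|\varrho''|\leq\varrho$. Hence the gradient of $(z_w)\mapsto\sum\varrho'(z_w)/\sum\varrho(z_w)$ has $\ell^1$ norm at most $2$, and
\begin{equation}\label{e:score}
|\sigma_{\xi,Q}(y)-\sigma_{\xi',Q}(y')|\leq2\max_{w\in Q}\left|(y-w(\xi))-(y'-w(\xi'))\right|.
\end{equation}

\subsection{Transport along the graphs}

For $\xi'\in I_j$ and $t\in\IR$, set
\begin{equation}\label{e:F}
F_j(\xi',t):=\sigma_{\xi',Q_j}\big(Y+t+\bw(\xi')-\bw(\xi)\big)-\sigma_{\xi,Q_j}(Y+t).
\end{equation}

\begin{lemm}\label{l:transport}
For every $T>0$,
$$\frac1n\sum_{j=1}^n\IE\sup_{\xi'\in I_j,\,|t|\leq T}|F_j(\xi',t)|\longrightarrow0.$$
\end{lemm}

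\begin{proof}
Let $\ell=\lfloor\sqrt n\rfloor$. Since $|F_j|\leq2$, the indices $j<\ell$ are negligible. Fix $j\geq\ell$. Let $\xi'$ be uniform on $I_j$, and independent of the other variables given $I_j$. The triple $(\xi',\bw,Z)$ has the same law as $(\xi,\bw,Z)$, and it defines the same cells $Q_i$ for $i\leq j$. Let $S'_i$ be the martingale built from it.

By \eqref{e:regular} and (P2), the cell $Q_{j-\ell}$ has $|\cdot|_{I_j}$-diameter at most $AD\lambda^\ell$. Then \eqref{e:score} gives $|S'_{j-\ell}-S_{j-\ell}|\leq2AD\lambda^\ell$. Therefore
$$\IE|F_j(\xi',0)|=\IE|S'_j-S_j|\leq2\,\IE|S_j-S_{j-\ell}|+2AD\lambda^\ell.$$
By orthogonality of martingale increments,
$$\sum_{j=\ell}^n\IE|S_j-S_{j-\ell}|^2=\sum_{j=\ell}^n\left(\IE S_{j-\ell}^2-\IE S_j^2\right)\leq\ell.$$
By the Cauchy--Schwarz inequality, the average of $\IE|F_j(\xi',0)|$ over $j$ tends to $0$. Changing $0$ into $t$ amounts to changing $Z$ into $Z+t$. As $\varrho(z-t)\leq e^{|t|}\varrho(z)$, we get
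$$\IE|F_j(\xi',t)|\leq e^{|t|}\,\IE|F_j(\xi',0)|.$$

It remains to pass to the supremum. By \eqref{e:score}, $F_j$ is $4$-Lipschitz in $t$. It varies by at most $2AD\lambda^i$ when $\xi'$ ranges over a dyadic subinterval of $I_j$ of length $2^{-i}|I_j|$. Hence, for every $i\geq0$,
$$\sup_{\xi'\in I_j,\,|t|\leq T}|F_j|\leq2AD\lambda^i+4\cdot2^{-i}+\frac{4^i}{|I_j|}\int_{I_j}\int_{-T}^{T+1}|F_j(\xi',t)|\,dt\,d\xi'.$$
We take expectations, average over $j$, and let $L$ and then $i$ tend to $+\infty$.
\end{proof}

\subsection{The drift argument}

Let $\bw_j$ be a conditionally independent copy of $\bw$ given $\ml G_j$. Thus $\bw_j\in Q_j$, and $(\xi,Y,\bw_j)$ has the same law as $(\xi,Y,\bw)$. If the graphs of $\bw$ and $\bw_j$ are not parallel over $I_j$, moving out along one and back along the other produces a translation. By lemma~\ref{l:transport}, this translation nearly preserves $\sigma_{\xi,Q_j}$.

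\begin{lemm}\label{l:drift}
For all $0<\kappa<1$ and $\alpha>0$,
$$\frac1n\sum_{j=1}^n\IP\left(|S_j|>\kappa,\ |\bw-\bw_j|_{I_j}>\alpha\right)\longrightarrow0.$$
\end{lemm}

\begin{proof}
We may assume that $\alpha\leq\kappa/4$. Fix $T\geq1$, and write $\sigma=\sigma_{\xi,Q_j}$ and $p=p_{\xi,Q_j}$. Define $\tilde F_j$ by \eqref{e:F}, with $\bw_j$ in place of $\bw$ and with the same $Y$. Let $M_j$ be the sum of the suprema of $|F_j|$ and $|\tilde F_j|$ on $I_j\times[-T-1,T+1]$. By lemma~\ref{l:transport}, $\frac1n\sum_j\IE M_j\to0$.

Suppose that $|\bw-\bw_j|_{I_j}>\alpha$. By the intermediate value theorem, there is $\xi'\in I_j$ such that
$$h:=(\bw-\bw_j)(\xi')-(\bw-\bw_j)(\xi)=\pm\alpha/2.$$
For $|t|\leq T$, we then have
$$|\sigma(Y+t+h)-\sigma(Y+t)|=|F_j(\xi',t)-\tilde F_j(\xi',t+h)|\leq M_j.$$
We iterate this along the multiples of $h$, and use that $\sigma$ is $2$-Lipschitz. This gives
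$$|\sigma(Y+t)-S_j|\leq\alpha+2TM_j/\alpha\qquad(|t|\leq T).$$
Suppose in addition that $|S_j|>\kappa$ and $M_j\leq\alpha\kappa/(8T)$. Then $\sigma=(\log p)'$ has constant sign and modulus at least $\kappa/2$ on $[Y-T,Y+T]$. Consequently,
\begin{equation}\label{e:growth}
p(Y+T)+p(Y-T)\geq e^{\kappa T/2}p(Y).
\end{equation}
Given $(\xi,Q_j)$, the density of $Y$ is proportional to $p$. So $\IE[p(Y\pm T)/p(Y)]=1$, and \eqref{e:growth} has probability at most $2e^{-\kappa T/2}$. The $j$-th probability in the statement is therefore at most
$$\frac{8T}{\alpha\kappa}\,\IE M_j+2e^{-\kappa T/2}.$$
We average over $j$, and let $L$ and then $T$ tend to $+\infty$.
\end{proof}

\subsection{Proof of theorem~\ref{t:smoothing}}

We now use the size of $E$ to produce nonparallel graphs at many scales. Set
$$q_j:=\frac{p_{\xi,Q_j}(Y)}{p_\xi(Y)}.$$
This is the conditional probability of the cell $Q_j$ given $(\xi,Y)$. It is nondecreasing in $j$, and $q_n=1$.

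\subsubsection{The total information}
Let $Q\in\ml Q_{I_0}$ and $i\in\mathbb Z$. By (P2), the elements $w\in Q$ with $w(\xi)\in[i,i+1]$ form a set of diameter at most $D+1$ for the supremum norm. As $E$ is $1$-separated, there are at most $C$ of them. Hence
$$\max_{Q\in\ml Q_{I_0}}p_{\xi,Q}(y)\leq\frac C{\sharp E}\sum_{|i|\leq L+1}e^{-|y-i|}.$$
It follows that
$$\IE[q_0\mid\xi]=\int_\IR\sum_Q\frac{p_{\xi,Q}(y)^2}{p_\xi(y)}\,dy\leq\int_\IR\max_Qp_{\xi,Q}(y)\,dy\leq CL^{-\eps}.$$
For $j\in\{k,2k,\dots,n\}$, set $\Delta_j:=\log(q_j/q_{j-k})\geq0$. Sums over $j$ below run over this set. By Markov's inequality, with probability $1-o(1)$,
\begin{equation}\label{e:total}
\sum_j\Delta_j=\log\frac1{q_0}\geq\frac\eps2\log L.
\end{equation}

\subsubsection{The information at one scale}
The number $e^{-\Delta_j}$ is the conditional probability of the cell $Q_{j-k}$ given $\ml G_j$. So, if $\ml H$ is a $\ml G_j$-measurable family of at most $M$ cells of $\ml Q_{I_{j-k}}$,
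\begin{equation}\label{e:tail}
\IP(Q_{j-k}\in\ml H,\ \Delta_j>t)\leq Me^{-t}.
\end{equation}
By \eqref{e:regular} and (P2), the cell $Q_j$ has $|\cdot|_{I_{j-k}}$-diameter at most $A^kD$. By (P3), it contains at most $e^{Ck}$ cells of $\ml Q_{I_{j-k}}$. Integrating \eqref{e:tail}, we get
\begin{equation}\label{e:upper}
\IE(\Delta_j-Ck)_+\leq1.
\end{equation}

Call $w\in E$ \emph{central} if the conditional law of $\bw$ given $\ml G_j$ gives mass more than $1/2$ to the closed unit ball of $|\cdot|_{I_{j-k}}$ around $w$. Two such balls intersect, so the central elements form a set of diameter at most $2$. By (P3), they lie in at most $C$ cells of $\ml Q_{I_{j-k}}$. Let $\ml C_j$ be the event that $\bw$ is central. Then \eqref{e:tail} gives
\begin{equation}\label{e:central}
\IE[\Delta_j\mathbf1_{\ml C_j}]\leq C,
\end{equation}
with $C$ independent of $k$.

Outside $\ml C_j$, one has $|\bw-\bw_j|_{I_{j-k}}>1$ with conditional probability at least $1/2$ given $\ml G_j$ and $\bw$. By \eqref{e:regular}, this inequality implies $|\bw-\bw_j|_{I_j}>A^{-k}$. Thus, for $0<\kappa<1$,
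\begin{equation}\label{e:noncentral}
\IP\left(\{|S_j|>\kappa\}\setminus\ml C_j\right)\leq2\,\IP\left(|S_j|>\kappa,\ |\bw-\bw_j|_{I_j}>A^{-k}\right).
\end{equation}

\subsubsection{Conclusion}
Let $\ml A$ be the event that $|S_i|>\kappa$ for all $0\leq i\leq n$. By \eqref{e:total}, \eqref{e:upper} and \eqref{e:central},
$$\frac\eps2\log L\,\big(\IP(\ml A)-o(1)\big)\leq\sum_j\IE[\Delta_j\mathbf1_{\ml A}]\leq C\frac nk+Ck\sum_j\IP(\ml A\setminus\ml C_j).$$
The last sum is $o(n)$ by \eqref{e:noncentral} and lemma~\ref{l:drift}. As $n\leq C\log L$, we obtain $\limsup\IP(\ml A)\leq C/(\eps k)$.

Outside $\ml A$, let $i^*$ be the largest $i\leq n$ such that $|S_i|\leq\kappa$. On $\ml A$, set $i^*=0$. This is a stopping time for the increasing filtration $\ml G_n\subset\dots\subset\ml G_0$. Therefore $S_n=\IE[S_{i^*}\mid\ml G_n]$, and
$$\int_0^1\|p'_\xi\|_{L^1}\,d\xi=\IE|S_n|\leq\IE|S_{i^*}|\leq\kappa+\IP(\ml A).$$
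The left-hand side depends neither on $\kappa$ nor on $k$, and its upper limit is at most $\kappa+C/(\eps k)$. This proves \eqref{e:goal}, and completes the proofs of theorems~\ref{t:smoothing} and~\ref{t:main}.\qed

\appendix

\section{Lacunary times}\label{a:lacunary}

The following statement is obtained by a nested interval construction, as in the work of Pollington~\cite{Po79} and de Mathan~\cite{dM80} on the circle.

\begin{prop}
Suppose that $t_{n+1}\geq qt_n>0$ for some $q>1$ and all $n$. Then, for every $s\in\ml T_g$, there is $x\in X_s$ such that $(xu_{t_n})$ is not dense.
\end{prop}

\begin{proof}
Endow $X_s$ with the metric induced by the Hilbert--Schmidt norm on the Lie algebra, and fix $x_0,y_0\in X_s$. The curve
$$c_n(\tau):=x_0\bar u_\tau u_{t_n}=x_0u_{t_n}\exp\left(\tau\,\mathrm{Ad}(u_{-t_n})\bar\bU\right)$$
is an orbit of a one-parameter subgroup, with speed $v_n=1+t_n^2$. By compactness, there is $\ell_0>0$ such that the ends of any arc of length $\ell\leq\ell_0$ of such an orbit are at distance at least $\ell/2$.

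The number of $n$ with $M^{k-1}<v_n\leq M^k$ is $\ml O(\log M)$, uniformly for $k\geq1$. Fix an integer $M$ for which it is less than $M/3$, and set $\eps=\ell_0/(4M^2)$. Suppose that we are given a closed interval $J_k$ of length $\ell_0M^{-k}$, and cut it into $M$ equal closed subintervals. If $M^{k-1}<v_n\leq M^k$, the set of $\tau\in J_k$ with $\dist(c_n(\tau),y_0)<\eps$ has diameter at most $4\eps/v_n\leq\ell_0M^{-k-1}$. It meets at most three subintervals. Hence some subinterval $J_{k+1}$ avoids all these sets.

Starting from any $J_1$, we obtain $\tau\in\bigcap_kJ_k$. For $x=x_0\bar u_\tau$, the sequence $(xu_{t_n})$ stays at distance at least $\eps$ from $y_0$.
\end{proof}

\end{document}
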